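# Polynomial mixing and invariance principles for the random walk on random walks in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a random walk on $\mathbb Z^d$ whose jump law depends on the number of particles at its current site, the particles forming a Poisson system of independent random walks. For every $d\ge3$, every density and every finite-range jump rule, we prove a strong law of large numbers and an annealed invariance principle, and we identify the kernel of the limiting covariance. For elliptic jump rules we also prove a quenched invariance principle. Outside perturbative regimes, the first two results were known for $d\ge5$ and $d\ge9$, respectively. The environment seen from the walker serves as an infinite-dimensional Markovian lift, and its memory acts through one scalar quantity, the arrival rate of new particles. We build a generalized coupling by controlling this rate. In a norm adapted to the control, its entropy cost is finite for $d\ge3$.

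**Keywords:** Random walk in dynamic random environment; Markovian lift; generalized coupling; invariance principle.

## 1 Introduction

Whether a particle driven by a fluctuating medium has an asymptotic velocity and Gaussian fluctuations is a basic question about random motion in random media. We address it for the *random walk on random walks*, the process $X$ on $\mathbb Z^d$ given by $X_0=0$ and
$$
\mathbb P\big(X_{n+1}=X_n+z\,\big|\,\omega,X_0,\dots,X_n\big)=\alpha\big(\omega_n(X_n),z\big).\tag{1.1}
$$
Here $\omega_n(x)$ is the number of particles at $x$ at time $n$. The particles perform independent random walks, and initially their numbers are independent Poisson variables of mean $\lambda>0$. Each $\alpha(k,\cdot)$ is a probability distribution on a fixed finite set of steps. Since particles are conserved, the time correlations of the medium decay only like $n^{-d/2}$, and its relaxation is not uniform in the initial state. In general the environment seen from the walker is not reversible and has no explicit invariant measure.

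General limit theorems for dynamic environments, such as [1, 9, 20], require uniform mixing and do not cover (1.1). For this model, Hilário, den Hollander, dos Santos, Sidoravicius and Teixeira [14] proved a law of large numbers and an annealed central limit theorem for $d=1$ at high density. Higher dimensions and low densities were treated in [4, 5]. These works use a drift that lets the walker leave old particles behind. For $d=1$, planarity gives non-perturbative results [15], and simulations of related models suggest anomalous fluctuations [2]. The closest work to ours is that of Bethuelsen and Völlering [3]. At arbitrary density, they prove the law of large numbers for $d\ge5$ and the annealed invariance principle for $d\ge9$. To our knowledge these are the best non-perturbative results for $d\ge2$, and no quenched invariance principle was known for the model.

Our aim is to cover every dimension in which the correlations are summable. For $d\ge3$, we show that the observations of the walker forget the initial configuration at a polynomial rate in total variation (Theorem 3.3). We deduce the law of large numbers and the annealed invariance principle with no condition on the density, the drift or the ellipticity (Theorem 3.4). Under ellipticity we obtain the quenched invariance principle (Theorem 3.5).

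The method comes from Hamaguchi's work on stochastic Volterra equations [13]. There a finite-dimensional noise drives an infinite-dimensional Markovian lift whose coefficients depend on the state through a finite-dimensional non-local functional. A control inserted in the noise compensates for this functional, and the norm of the state space is changed so that the control has finite entropy. This gives a generalized coupling in the sense of [8, 12]. In our model the functional is the conditional rate at which the walker meets new particles, and the noise is the randomness of their arrivals. We steer the rate to a value that does not depend on the initial configuration. The control at time $n$ is at most about $n^{-d/4}$. This bound is summable only for $d\ge5$, but the entropy involves its square, which is summable for $d\ge3$. A similar gain from square summability appears in the theory of $g$-measures [17], and repeated coupling attempts under polynomial memory appear in [11]. The ergodic theorem of [13] assumes exponentially decaying memory, so we use its idea and none of its results.

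The limit theorems follow from the mixing estimate by adapting three known arguments: Ibragimov's doubling argument [16], the dyadic martingale approximation of Peligrad and Utev [19], and the two-walker method of Bolthausen and Sznitman [6], as used in [9].

We comment on the scope of the results. They say nothing about $d\le2$, and our mixing exponent is not meant to be optimal. We do not extend the large deviation estimates of [3]. The independence of the particles is used in an essential way, so the exclusion process is not covered.

Section 2 introduces the lift and Section 3 states the results. The coupling and mixing estimates are proved in Section 4, and the limit theorems in Section 5. The Appendix contains two elementary facts about random walks.

## 2 Preliminaries

We write $|\cdot|$ for the maximum norm, $\|\cdot\|_q$ for $L^q$ norms of random variables, and $d_{\rm TV}(\mu,\mu')=\sup_A|\mu(A)-\mu'(A)|$ for measures of equal mass. The following assumption holds throughout.

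**Assumption 1.** We have $d\ge3$ and $\lambda>0$. The support of the step distribution $p$ of the particles is not contained in an affine hyperplane. There is an integer $R$ such that $p$ is supported in $\{|z|\le R-1\}$ and each $\alpha(k,\cdot)$ is supported in $\{|z|\le R\}$.

Positive constants $C,c$ may change from line to line. They depend on $p,R,\lambda$ and on the exponents and levels fixed in each statement. In Sections 2 and 4 they do not depend on $\alpha$.

### 2.1 Standard estimates

For a martingale $M$ with $M_0=0$ and $q\ge2$, Burkholder's inequality [7] reads
$$
\|M_n\|_q\le C_q\Big(\big\|\langle M\rangle_n^{1/2}\big\|_q+\big\|\max_{j\le n}|M_j-M_{j-1}|\big\|_q\Big).\tag{2.1}
$$
If $F$ is a sum of independent Bernoulli variables with means $q_i$, Le Cam's inequality [18] gives
$$
d_{\rm TV}\big({\rm Law}(F),{\rm Poi}(a)\big)\le\sum_iq_i^2+\Big|\sum_iq_i-a\Big|.\tag{2.2}
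$$
For the relative entropy we use the chain rule, Pinsker's inequality, and the bound
$$
\mathbb Q\big(d\mathbb Q/d\mathbb P>M\big)\le\frac{D_{\rm KL}(\mathbb Q\|\mathbb P)+1}{\log M},\qquad M>1,\tag{2.3}
$$
which follows from Markov's inequality and $x\log x\ge-1$.

Let $p_j$ be the $j$-step distribution of a particle, and put $p_*=\max_zp(z)<1$. The next lemma is proved in the Appendix.

**Lemma 2.1.** *We have $\max_xp_j(x)\le K_j:=C(1+j)^{-3/2}$. Moreover, there is $e_*>0$ with the following property. For any starting point and any sequence $(x_j)_{j\ge1}$ in $\mathbb Z^d$, a walk $S$ with step distribution $p$ or $p(-\,\cdot)$ satisfies $S_j\ne x_j$ for all $j\ge1$ with probability at least $e_*$.*

### 2.2 The Markovian lift

For $\eta\in\mathbb N_0^{\mathbb Z^d}$, let $\mathbb P_\eta$ be the law of the system with $\omega_0=\eta$, and let $\mathbb P_\nu=\int\mathbb P_\eta\,\nu(d\eta)$. The Poisson product measure is denoted by $\nu_\lambda$. The particles have starting points $y_i$ and trajectories $S^i$. The $\sigma$-field $\mathcal F_n$ is generated by the particles and the walker up to time $n$. Put
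$$
\eta_n=\omega_n(X_n+\cdot),\qquad \xi_n=\big(\eta_n(0),X_{n+1}-X_n\big),\qquad \xi^n=(\xi_{n+j})_{j\ge0},\qquad\xi=\xi^0 .
$$
Then $(\eta_n)$ is a Markov chain, with kernel denoted by $P$. Let $\mathbf P^n_\nu$ be the law of $\xi^n$ under $\mathbb P_\nu$. Given $\mathcal F_k$, the law of $\xi^{k+n}$ is $\mathbf P^n_{\eta_k}$.

We shall reveal a particle only when it meets the walker. Regard $X_0,\dots,X_j$ as a fixed path. Let $s_j(y)$ be the probability that a particle started at $y$ avoids this path at times $0,\dots,j$. For $j\ge1$ define
$$
f_j(y)=s_{j-1}(y)-s_j(y),\qquad e_j=\sum_yf_j(y),\qquad h_j(y)=\frac{f_j(y)}{s_{j-1}(y)}\quad(y\ne0).
$$
By time reversal, $e_j$ is the probability that a reversed walk started at $X_j$ avoids $X_{j-1},\dots,X_0$. Lemma 2.1 therefore gives, for $y\neq0$,
$$
s_j(y),\,e_j\in[e_*,1],\qquad f_j(y)\le K_j,\qquad h_j(y)\le p_*\wedge\frac{K_j}{e_*},\qquad\sum_{j\ge1}h_j(y)\le\frac1{e_*}.\tag{2.4}
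$$
Let $g_{k,j}\le K_{j-k}$ be the probability that a particle at $X_k$ at time $k$ next meets the path at time $j$. Decomposing at the last meeting before time $j$ gives the Volterra identity
$$
f_j(y)=p_j(X_j-y)-\sum_{k=0}^{j-1}g_{k,j}\,p_k(X_k-y),\qquad\text{and hence}\qquad e_j=1-\sum_{k=0}^{j-1}g_{k,j}.\tag{2.5}
$$

The *history up to step $j$* consists of $X_0,\dots,X_{j+1}$, the labels of the particles met by time $j$, and their trajectories from the first meeting until time $j$. It is $\mathcal F_{j+1}$-measurable. Let $I_j$ be the set of particles not met by time $j$. Note that $s_j,f_j,e_j,h_j$ are determined by the history up to step $j-1$.

**Lemma 2.2.** *Let $\eta(0)=0$. Under $\mathbb P_\eta$, the first jump $X_1$ has law $\alpha(0,\cdot)$, and step $j\ge1$ of the history is generated as follows.*

*(a) The particles already met make independent steps with law $p$.*

*(b) Independently, each $i\in I_{j-1}$ arrives at $X_j$ with probability $h_j(y_i)$.*

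*(c) The walker jumps with law $\alpha(k,\cdot)$, where $k$ is the number of particles now at $X_j$.*

*Proof.* Fix a possible history up to step $j-1$. Given all trajectories, its probability is a product of values of $\alpha$, which the history determines, times $\prod_i\mathbf 1\{S^i\in E_i\}$. Here $E_i$ concerns only $S^i_0,\dots,S^i_{j-1}$. For $i\in I_{j-1}$ it is the event of avoiding the path, and all but finitely many $E_i$ have probability one. Given the history, the trajectories are therefore independent, with $S^i$ conditioned on $E_i$. This gives (a) and (b), and (c) is (1.1). ∎

The mean number of arrivals at step $j$ is
$$
\Lambda_j=\sum_{i\in I_{j-1}}h_j(y_i).
$$
This is the functional that we shall control. Identity (2.5) suggests how to measure the initial state.

**Definition 2.3.** For $\theta>0$ and $L>0$, let
$$
D_k(\eta)=\max_{|x|\le Rk}\big|p_k*\eta(x)-\lambda\big|,\qquad[\eta]_\theta=\sup_{k\ge0}(1+k)^\theta D_k(\eta),
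$$
and let $\mathcal B(\theta,L)=\{\eta:\eta(0)=0,\ [\eta]_\theta\le L\}$. We call $\eta$ *admissible* if $[\eta]_\theta<\infty$ for some $\theta>1/2$.

## 3 Main results

The first theorem is the key step. It plays the role of the small-set condition in a Harris-type argument.

**Theorem 3.1.** *Let $\theta\in(\frac12,\frac34)$ and $L>0$. There are $c_1,C,T>0$ with the following property. For every integer $\ell\ge T$ and all probability measures $\mu,\mu'$ on $\mathcal B(\theta,L)$, there are $\mathcal F_{\ell+1}$-measurable weights $H,H'$ with values in $[0,1]$ such that $\mathbb E_\mu H=\mathbb E_{\mu'}H'=c_1$ and*
$$
\sup_A\big|\mathbb E_\mu[H\mathbf 1_A(\xi)]-\mathbb E_{\mu'}[H'\mathbf 1_A(\xi)]\big|\le C\ell^{1/2-\theta}.
$$

The second theorem says that the walker cannot accumulate atypical environments, whatever its jump rule.

**Theorem 3.2.** *Let $0<\theta\le\theta'<\frac34$ and $1\le q<\infty$. Then $[\,\cdot\,]_\theta\in L^q(\nu_\lambda)$, and*
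$$
\big\|[\eta_n]_\theta\big\|_{L^q(\mathbb P_\eta)}\le C\big(1+(1+n)^{\theta-\theta'}[\eta]_{\theta'}\big)
$$
*for all $\eta$ and $n\ge0$, with $C$ independent of $\alpha$.*

In particular, $\nu_\lambda$-almost every configuration is admissible. Together the two theorems give polynomial mixing.

**Theorem 3.3.** *The kernel $P$ has an invariant probability measure $\pi$ under which $[\,\cdot\,]_\theta$ has all moments for every $\theta<\frac34$. For $\theta\in(\frac12,\frac34)$ and $\delta=(2\theta-1)/8$,*
$$
d_{\rm TV}\big(\mathbf P^n_\eta,\mathbf P^0_\pi\big)\le C\big(1+[\eta]_\theta\big)n^{-\delta}\qquad\text{for all $\eta$ and $n\ge1$}.\tag{3.1}
$$

Set $v=\mathbb E_\pi X_1$ and $Z_n=X_n-X_0-nv$. Extend $Z$ to real times by linear interpolation, and let $B^n(t)=n^{-1/2}Z_{nt}$ for $t\in[0,1]$.

**Theorem 3.4.** *There is a nonnegative definite matrix $\Sigma$ such that (i) and (ii) below hold under $\mathbb P_\eta$ for every admissible $\eta$, and hence under $\mathbb P_{\nu_\lambda}$.*

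*(i) $X_n/n\to v$ almost surely.*

*(ii) $B^n$ converges in law in $C([0,1];\mathbb R^d)$ to a Brownian motion with covariance $\Sigma$.*

*Moreover, $w^\top\Sigma w=0$ if and only if $z\mapsto w\cdot z$ is constant on $\bigcup_k\operatorname{supp}\alpha(k,\cdot)$.*

For the quenched theorem the walker needs randomness of its own.

**Assumption 2.** There are $\kappa>0$ and a set $\mathcal U$, not contained in an affine hyperplane, such that $\alpha(k,z)\ge\kappa$ for all $k\ge0$ and $z\in\mathcal U$.

**Theorem 3.5.** *Under Assumption 2, $\Sigma$ is positive definite. For $\mathbb P_{\nu_\lambda}$-almost every space-time environment $\omega$, the conditional law of $B^n$ given $\omega$ converges to the law of a Brownian motion with covariance $\Sigma$.*

**Remark 3.6.** The results include the case where the walker and the particles have the same velocity, so that the walker never outruns the particles it has met. Assumption 2 cannot simply be dropped from Theorem 3.5: if every $\alpha(k,\cdot)$ is a point mass, then $X$ is a function of $\omega$.

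## 4 Proofs of the mixing results

### 4.1 Proof of Theorem 3.1: Construction of a generalized coupling

Fix $\theta$ and $L$. Let $T$ be an integer so large that $2K_j\le e_*$ for $j>T$. For $\eta\in\mathcal B(\theta,L)$, let $\mathbb Q_\eta$ be the law of the *controlled history*. It follows Lemma 2.2, except that $h_j(y_i)$ in (b) is replaced by $u_jh_j(y_i)$, where
$$
u_j=0\quad(j\le T),\qquad u_j=2\wedge\frac{\lambda e_j}{\Lambda_j}\quad(j>T).
$$
Put $V_j=\Lambda_j-\lambda e_j$. For $j>T$, the number $u_j\Lambda_j$ lies between $\Lambda_j$ and $\lambda e_j$, and it equals $\lambda e_j$ unless $|V_j|>\lambda e_*/2$. It follows that
$$
|1-u_j|\Lambda_j\le|V_j|+\lambda\mathbf 1_{\{j\le T\}},\qquad (1-u_j)^2\Lambda_j\le\frac{2V_j^2}{\lambda e_*}\quad(j>T).\tag{4.1}
$$

**Lemma 4.1.** *We have $\|V_j\|_{L^4(\mathbb Q_\eta)}\le C(j^{-\theta}+Tj^{-3/2})$ for all $j\ge1$, with $C$ independent of $T$, $\alpha$ and $\eta\in\mathcal B(\theta,L)$.*

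*Proof.* Let $M^i_j=\mathbf 1\{i\in I_j\}/s_j(y_i)$, so that $M^i_0=1$ and $\Lambda_j=\sum_if_j(y_i)M^i_{j-1}$. Let $b^i_r$ be the indicator that particle $i$ arrives at step $r$. Since $1/s_{r-1}=(1-h_r)/s_r$,
$$
M^i_r-M^i_{r-1}=\zeta^i_r+(1-u_r)\frac{h_r(y_i)}{s_r(y_i)}\mathbf 1_{\{i\in I_{r-1}\}},\qquad\zeta^i_r:=\frac{u_rh_r(y_i)-b^i_r}{s_r(y_i)}\mathbf 1_{\{i\in I_{r-1}\}}.
$$
Define
$$
U_j(k,x)=p_k*\eta(x)-\lambda+\sum_{r<j}\sum_ip_k(x-y_i)\,\zeta^i_r .
$$
Apply (2.5) to the terms $1+\sum_{r<j}\zeta^i_r$ of $M^i_{j-1}$, and (2.4) to the remaining terms. This yields
$$
|V_j|\le|U_j(j,X_j)|+\sum_{k<j}K_{j-k}|U_j(k,X_k)|+\frac{K_j}{e_*}\sum_{r<j}|1-u_r|\Lambda_r.\tag{4.2}
$$

Fix $k$ and $|x|\le Rk$. When the $b^i_r$ are revealed one at a time, the double sum in $U_j(k,x)$ is a $\mathbb Q_\eta$-martingale with increments at most $K_k/e_*$. By (2.4), its predictable quadratic variation is at most
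$$
\frac2{e_*^2}\sum_ip_k(x-y_i)^2\sum_rh_r(y_i)\le\frac2{e_*^3}K_k\,p_k*\eta(x)\le CK_k .
$$
By (2.1), its $L^q$ norm is at most $C_q(1+k)^{-3/4}$. Taking the maximum over $|x|\le Rk$ costs a factor $(2Rk+1)^{d/q}$. Choose $q\ge4$ with $d/q\le\frac34-\theta$. Since $|X_k|\le Rk$ and $[\eta]_\theta\le L$, we get $\|U_j(k,X_k)\|_4\le C(1+k)^{-\theta}$.

Let $A_j=T+\sum_{r\le j}\|V_r\|_4$. From (4.1), (4.2) and $\sum_{k<j}K_{j-k}(1+k)^{-\theta}\le Cj^{-\theta}$, we obtain
$$
\|V_j\|_4\le Cj^{-\theta}+Cj^{-3/2}A_{j-1}.
$$
Thus $A_j\le(1+Cj^{-3/2})A_{j-1}+Cj^{-\theta}$. Since $\sum j^{-3/2}<\infty$, this gives $A_j\le C(T+j^{1-\theta})$. Substituting back proves the lemma. ∎

*Proof of Theorem 3.1.* Let $\mathbb Q$ and $\mathbb P$ be the joint laws of $\eta\sim\mu$ and the controlled, respectively true, history. Primes refer to the same objects for $\mu'$.

*Step 1: a reference law.* The *record* is the sequence $(\chi_j,X_{j+1})_{j\ge0}$, where $\chi_j$ is the unlabelled configuration at time $j$ of the particles met so far. The record determines $\xi$. Define a law $\mathbf R$ on records by keeping (a) and (c) and replacing (b) as follows: there are no arrivals for $j\le T$, and ${\rm Poi}(\lambda e_j)$ arrivals for $j>T$. This law does not depend on $\eta$.

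For $j>T$, let $t_j$ be the total variation distance between ${\rm Poi}(\lambda e_j)$ and the conditional law under $\mathbb Q$ of the number of arrivals at step $j$. By (2.2) and (2.4),
$$
t_j\le CK_j+\lambda\mathbf 1\{|V_j|>\lambda e_*/2\}.
$$
Lemma 4.1 gives, for $\ell\ge T$ and with $C$ independent of $T$,
$$
\sum_{j>\ell}\mathbb E_{\mathbb Q}t_j\le C\sum_{j>\ell}\big(j^{-3/2}+j^{-4\theta}+T^4j^{-6}\big)\le C\ell^{-1/2}.\tag{4.3}
$$
Run $\mathbb Q$ up to step $\ell$ and continue in two ways, by $\mathbb Q$ and by the rules of $\mathbf R$. As long as the records agree, couple the numbers of arrivals optimally and use the same moves in (a) and (c). The probability that the records ever differ is then bounded by (4.3).

Now fix $T$ so that $CT^{-1/2}\le\frac18$ in (4.3). Taking $\ell=T$ shows that the law of the record under $\mathbb Q$ is within $\frac18$ of $\mathbf R$. From here on, constants may depend on $T$.

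*Step 2: the cost of the control.* The relative entropy of ${\rm Ber}(uh)$ with respect to ${\rm Ber}(h)$ is at most their $\chi^2$-divergence, $(1-u)^2h/(1-h)$. Step $j$ therefore costs at most $(1-u_j)^2\Lambda_j/(1-p_*)$. Let $\mathbb Q^\ell$ be the law that uses the control up to step $\ell$ and the true dynamics afterwards. By the chain rule, (4.1) and Lemma 4.1,
$$
D_{\rm KL}(\mathbb Q^\ell\|\mathbb P)\le C+C\sum_{j>T}\mathbb E_{\mathbb Q}V_j^2\le C,\qquad D_{\rm KL}(\mathbb Q\|\mathbb Q^\ell)\le C\sum_{j>\ell}\mathbb E_{\mathbb Q}V_j^2\le C\ell^{1-2\theta}.\tag{4.4}
$$
This is where $\theta>1/2$ is needed. The density $\mathcal E=d\mathbb Q^\ell/d\mathbb P$ depends only on $\eta$ and the history up to step $\ell$. By (2.3), there is $M$, independent of $\ell$ and $\mu$, such that $\mathbb Q(\mathcal E>M)\le\frac18$.

*Step 3: the weights.* Let $\rho$ be the law of the record up to step $\ell$ under $\mathbf 1_{\{\mathcal E\le M\}}\mathbb Q$. Both $\rho$ and $\rho'$ share mass at least $\frac34$ with the corresponding marginal of $\mathbf R$. Hence there is a measure $\bar\rho\le\rho\wedge\rho'$ of mass $\frac12$. Set
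$$
G=\mathbf 1_{\{\mathcal E\le M\}}\frac{d\bar\rho}{d\rho}(\text{record up to step }\ell),\qquad H=\frac{G\mathcal E}M .
$$
Then $0\le G,H\le1$ and $H\,\mathbb P=M^{-1}G\,\mathbb Q^\ell$. This measure has mass $c_1=1/(2M)$.

By (4.4) and Pinsker's inequality, $G\,\mathbb Q^\ell$ is within $C\ell^{1/2-\theta}$ of $G\,\mathbb Q$. By Step 1, the law of the record under $G\,\mathbb Q$ is within $C\ell^{-1/2}$ of $\bar\rho$ continued by the rules of $\mathbf R$. This last measure is the same for $\mu$ and $\mu'$, which proves the theorem. ∎

### 4.2 Proof of Theorem 3.2: A Lyapunov estimate

Fix $\theta''\in(\theta',\frac34)$. We may take $q$ so large that $d/q\le\frac34-\theta''$ and $q(\theta''-\theta)>1$.

Under $\nu_\lambda$, inequality (2.1) gives
$$
\|p_k*\eta(x)-\lambda\|_q\le C\Big(\sum_yp_k(y)^2\Big)^{1/2}\le CK_k^{1/2}.
$$
Hence $\|D_k\|_q\le C(1+k)^{-\theta''}$. Summing the $q$-th powers of $(1+k)^\theta D_k$ proves the first assertion.

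For the second, let $1\le t\le(k+1)\wedge n$, condition on $\mathcal F_{n-t}$, and write $D=D_{k+t}(\eta_{n-t})$. Let $x$ lie in the ball of radius $R(k+t)$ about $X_{n-t}$. Then $p_k*\omega_n(x)=\sum_ip_k(x-S^i_n)$ is a sum of independent variables in $[0,K_k]$, and its mean is within $D$ of $\lambda$. By (2.1), its centred conditional $L^q$ norm is at most $CK_k^{1/2}(1+D)$.

This ball has at most $C(1+k)^d$ points. It contains the ball of radius $Rk$ about $X_n$, however the walker moves. Therefore
$$
\big\|\big(D_k(\eta_n)-D_{k+t}(\eta_{n-t})\big)_+\big\|_q\le C(1+k)^{-\theta''}\big(1+\|D_{k+t}(\eta_{n-t})\|_q\big).\tag{4.5}
$$
Iterate (4.5) with the largest allowed $t$ until time $0$ is reached. The number $1+k$ doubles at each iteration except possibly the last. Since $\prod_i(1+C2^{-i\theta''})<\infty$, all the norms appearing on the right are at most $C(1+D_{k+n}(\eta))$. Summing the errors gives
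$$
\big\|\big(D_k(\eta_n)-D_{k+n}(\eta)\big)_+\big\|_q\le C(1+k)^{-\theta''}\big(1+D_{k+n}(\eta)\big).
$$
Finally, $(1+k)^\theta D_{k+n}(\eta)\le(1+n)^{\theta-\theta'}[\eta]_{\theta'}$. Multiplying the last display by $(1+k)^\theta$ and summing $q$-th powers over $k$ completes the proof. ∎

### 4.3 Proof of Theorem 3.3: Repeated coupling attempts

Take $z\in\operatorname{supp}p$ and $k=|y|$. Then $\eta(y)p(z)^k\le p_k*\eta(y+kz)\le\lambda+[\eta]_\theta$. By Theorem 3.2, the Cesàro averages of $\nu_\lambda P^n$ are therefore tight in the product topology. Since $P$ maps bounded local functions to bounded local functions, any limit point $\pi$ is invariant. The moment bounds pass to $\pi$ by lower semicontinuity.

Fix $\theta\in(\frac12,\frac34)$, and put $\beta=(2\theta-1)/4$ and $\theta_0=\frac12+\beta=\theta-\beta$. We claim that there are $L,c_0>0$ such that
$$
\mathbb P_\eta\big(\eta_\ell\in\mathcal B(\theta_0,L)\big)\ge c_0\qquad\text{whenever $\ell\ge1$ and }[\eta]_\theta\le\ell^\beta.\tag{4.6}
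$$
Indeed, Theorem 3.2 bounds the means of $[\eta_{\ell-1}]_{\theta_0}$ and $[\eta_\ell]_{\theta_0}$ by a constant. Also,
$$
\mathbb P_\eta\big(\eta_\ell(0)=0\,\big|\,\mathcal F_{\ell-1},X_\ell\big)=\prod_i\big(1-p(X_\ell-S^i_{\ell-1})\big)\ge\exp\Big(-\frac{\lambda+[\eta_{\ell-1}]_{\theta_0}}{1-p_*}\Big).\tag{4.7}
$$
Jensen's inequality bounds $\mathbb P_\eta(\eta_\ell(0)=0)$ from below, and Markov's inequality gives (4.6) for large $L$.

Let $\nu_0=\delta_\eta$ and $\nu_0'=\pi$. By Theorem 3.2, there is $A=C(1+[\eta]_\theta)\ge1$ that bounds the mean of $[\,\cdot\,]_\theta$ under every $\nu_0P^n$ and $\nu'_0P^n$. Fix a large $\ell$, and put $s=2\ell+1$ and $m_i=(1-c_0c_1/2)^i$. We construct measures $\nu_i\le\nu_0P^{is}$ and $\nu_i'\le\nu_0'P^{is}$ of mass $m_i$.

Suppose that $m_i\ge2A\ell^{-\beta}$. Then $\nu_i$ gives mass at least $m_i/2$ to $\{[\,\cdot\,]_\theta\le\ell^\beta\}$. By (4.6), $\nu_iP^\ell\ge\frac12c_0m_i\,\mu$ for some probability measure $\mu$ on $\mathcal B(\theta_0,L)$. Obtain $\mu'$ in the same way and apply Theorem 3.1. Let $\Gamma,\Gamma'$ be the laws of $\eta_{\ell+1}$ under $H\,\mathbb P_\mu$ and $H'\,\mathbb P_{\mu'}$, and set
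$$
\nu_{i+1}=\nu_iP^s-\tfrac12c_0m_i\Gamma,\qquad\nu'_{i+1}=\nu'_iP^s-\tfrac12c_0m_i\Gamma'.
$$
These measures are nonnegative and have mass $m_{i+1}$. By the Markov property, $d_{\rm TV}(\mathbf P^k_\Gamma,\mathbf P^k_{\Gamma'})\le C\ell^{-\beta}$ for all $k\ge0$.

Stop at the first index $N$ with $m_N<2A\ell^{-\beta}$. Then $N\le C\log\ell$, uniformly in $\eta$. For $n\ge Ns$,
$$
d_{\rm TV}(\mathbf P^n_\eta,\mathbf P^n_\pi)\le C\ell^{-\beta}\sum_{i<N}m_i+m_N\le CA\ell^{-\beta}.
$$
For large $n$ we may take $\ell=\lfloor\sqrt n\rfloor$. Since $\mathbf P^n_\pi=\mathbf P^0_\pi$ and $\delta=\beta/2$, this proves (3.1). ∎

## 5 Limit theorems for the walker

The rate in (3.1) is not summable. It suffices nevertheless, because (3.1) holds conditionally on the past with a prefactor that has all moments. In this section $W(\eta)=1+[\eta]_{3/5}$, and $\delta,\beta,\theta_0,L$ are those of Section 4.3 for $\theta=3/5$. Theorem 3.2 gives $\|W(\eta_k)\|_{L^q(\mathbb P_\eta)}\le C_qW(\eta)$ for all $k$.

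### 5.1 Moment estimates

**Lemma 5.1.** *Let $F$ be bounded and $\mathcal F_k$-measurable, and let $G=\varphi(\xi^{k+g})$ with $\varphi$ bounded and $g\ge1$. For conjugate exponents $a,b\in(1,\infty)$ and any $q\ge1$, under $\mathbb P_\nu$,*
$$
\big|\mathbb E_\nu[FG]-\mathbb E_\nu F\,\mathbb E_\pi\varphi(\xi)\big|\le2g^{-\frac\delta{2a}}\|F\|_a\big(\|G\|_b+\|\varphi\|_{L^b(\mathbf P^0_\pi)}\big)+C_q\,\nu(W^q)\,g^{-\frac{q\delta}2}\|F\|_\infty\|\varphi\|_\infty .
$$

*Proof.* Let $\rho=\mathbf P^g_{\eta_k}$ and $\phi=d_{\rm TV}(\rho,\mathbf P^0_\pi)$. The left side equals $|\mathbb E_\nu[F\int\varphi\,d(\rho-\mathbf P^0_\pi)]|$. By Hölder's inequality, the inner integral is at most $(2\phi)^{1/a}(\int|\varphi|^b\,d(\rho+\mathbf P^0_\pi))^{1/b}$ in absolute value. On $\{\phi\le g^{-\delta/2}\}$, apply Hölder's inequality again. By (3.1), the complement has probability at most $C_q\nu(W^q)g^{-q\delta/2}$. ∎

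**Lemma 5.2.** *There is a matrix $\Sigma$ such that, for all $\eta$ and $n\ge1$,*
$$
\mathbb E_\eta|Z_n|^4\le CW(\eta)^Cn^2,\quad|\mathbb E_\eta Z_n|\le CW(\eta)^Cn^{\frac12-c},\quad\big|\mathbb E_\eta Z_nZ_n^\top-n\Sigma\big|\le CW(\eta)^Cn^{1-c}.
$$

*Proof.* Fix $w\in\mathbb R^d$ and write $Y_n=w\cdot Z_n$. Shifting a time interval by $g$ changes the increment of $Y$ over it by at most $Cg$.

*Stationary variance.* Let $\sigma_n=\|Y_n\|_{L^2(\mathbb P_\pi)}$, $\varepsilon\in(0,\frac14]$ and $g=\lceil n^\varepsilon\rceil$. For $m\le n$, write $Y_{n+m}=Y_n+(Y_{n+g+m}-Y_{n+g})+O(g)$. By Lemma 5.1 with $q$ large, the covariance of the first two terms is at most $Cg^{-\delta/4}\sigma_n\sigma_m+C_\varepsilon$ in absolute value. Taking $m=n=2^j$ shows that $x_j=2^{-j/2}\sigma_{2^j}$ satisfies
$$
|x_{j+1}-x_j|\le C_\varepsilon\big(2^{-j\varepsilon\delta/4}x_j+2^{j(\varepsilon-1/2)}\big).\tag{5.1}
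$$
Now take $\varepsilon=\frac14$. By (5.1), $x_j$ converges geometrically fast to some $\sigma\ge0$. Binary expansion of $n$ gives $\sigma_n\le C\sqrt n$, so the decomposition above yields
$$
|\sigma_{n+m}^2-\sigma_n^2-\sigma_m^2|\le Cn^{1-c},\qquad m\le n.
$$
Binary expansion once more gives $|\sigma_n^2-n\sigma^2|\le Cn^{1-c}$. By polarization, $\sigma^2=w^\top\Sigma w$ for a nonnegative definite matrix $\Sigma$.

*Fourth moment.* Let $\nu=\frac12(\delta_\eta+\pi)$ and $a_n=\sup_k\|Y_{k+n}-Y_k\|_{L^4(\mathbb P_\nu)}$. The stationary $L^4$ norm of $Y_n$ is at most $2a_n$. With $g=\lceil n^{1/4}\rceil$, put
$$
F=Y_{k+n}-Y_k,\qquad G=Y_{k+2n+g}-Y_{k+n+g}.
$$
Fix $q$ large. For $n\ge n_1:=CW(\eta)^C$, the last term in Lemma 5.1 is at most $1$ for all products $F^iG^j$ with $i+j\le4$. The lemma with a constant first factor gives $|\mathbb E_\nu F|\le Cg+Cn^{-c}a_n$. Applying it to $F^3G$, $F^2G^2$ and $FG^3$, we find
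$$
\mathbb E_\nu(F+G)^4\le(2+Cn^{-c})a_n^4+Cga_n^3+Cna_n^2+C\le3a_n^4+Cn^2,
$$
after enlarging $n_1$. Hence $a_{2n}\le3^{1/4}a_n+C\sqrt n$ for $n\ge n_1$. Since $3^{1/4}<\sqrt2$, $a_n\le Cn$, and $(a_n)$ is subadditive, we obtain $a_n\le C\sqrt{n_1n}$.

*Mean and covariance.* By (3.1), the law of $Z_{g+n}-Z_g$ under $\mathbb P_\eta$ is within $CW(\eta)g^{-\delta}$ of the law of $Z_n$ under $\mathbb P_\pi$. Couple the two variables optimally. The Cauchy–Schwarz inequality and the fourth moment bounds give the last two estimates. ∎

### 5.2 Proof of Theorem 3.4: The annealed limit and its covariance

By Lemma 5.1, the sequence $\xi$ is mixing under $\mathbb P_\pi$, so $X_n/n\to v$ holds $\mathbb P_\pi$-almost surely. This is a shift-invariant event for $\xi$. Hence (3.1) gives (i).

Under $\mathbb P_\pi$, the fourth moment bound makes $(B^n)$ tight and the squares of its increments uniformly integrable. Any limit is continuous and centred, and its increment over $[s,t]$ has covariance $(t-s)\Sigma$. Its increments are independent, by Lemma 5.1 with gaps $\lceil n^{1/4}\rceil$. It is therefore a Brownian motion with covariance $\Sigma$. Deleting the first $k$ steps changes $B^n$ by $O(k/\sqrt n)$. Letting $n\to\infty$ and then $k\to\infty$, we obtain (ii) from (3.1).

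If $w\cdot z$ is constant on all the supports, then $w\cdot Z_n=0$. Conversely, suppose that $\alpha(k,z)>0$, $\alpha(k',z')>0$ and $w\cdot z\ne w\cdot z'$, but $w^\top\Sigma w=0$. Then $x_j\to0$ in (5.1). Iterating (5.1) from $j$ to infinity gives $x_j\le C_\varepsilon2^{j(\varepsilon-1/2)}$. Thus
$$
\sigma_n\le C_\varepsilon n^\varepsilon\qquad\text{for every }\varepsilon>0.\tag{5.2}
$$
We derive a contradiction in two steps.

*Step 1: two possible displacements.* We claim that there are $n_0,L',c_2>0$ and points $x,x'$ with $x-x'=z-z'$ such that, for all $\eta\in\mathcal B(\theta_0,L)$,
$$
\mathbb P_\eta\big(X_{n_0}=y,\ \eta_{n_0}\in\mathcal B(\theta_0,L')\big)\ge c_2,\qquad y\in\{x,x'\}.\tag{5.3}
$$
Fix $z_0\in\operatorname{supp}\alpha(0,\cdot)$ and a large integer $T$. Let $E$ be the event that the first $T+1$ jumps equal $z_0$ and no particle is met by time $T$. Since $\Lambda_j\le(\lambda+L)/e_*$ and $h_j\le p_*$, we have $\mathbb P_\eta(E)\ge c_T>0$.

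For the jump rule $\alpha\equiv\delta_{z_0}$, the event $E$ has full $\mathbb Q_\eta$-probability. Lemma 4.1 therefore gives $|V_{T+1}|\le CT^{-1/2}$ on $E$. By (2.2), the law of $\eta_{T+1}(0)$ given $E$ is within $CT^{-1/2}$ of a Poisson law with mean in $[\lambda e_*,\lambda]$. Fix $T$ so large that both $k$ and $k'$ have conditional probability bounded below. Then each of $z,z'$ is the next jump with probability bounded below.

By Theorem 3.2, we may also require $[\eta_{T+1}]_{\theta_0}$ to be at most a large constant. Then (4.7) lets us require $\eta_{T+2}(0)=0$. A further use of Theorem 3.2 gives (5.3) with $n_0=T+2$.

*Step 2: decay of the characteristic function.* Let $\psi_n(\eta)=\mathbb E_\eta e^{\mathrm it\,w\cdot X_n}$, where $t>0$ is small. Fix $\eta\in\mathcal B(\theta_0,L)$ and a large $\ell$, and put $s_1=n_0+\ell+1$. Let $\mu,\mu'$ be the conditional laws of $\eta_{n_0}$ on the two events in (5.3), and take $H,H'$ from Theorem 3.1.

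The law of $(X_{s_1},\eta_{s_1})$ decomposes as $\Gamma_0+c_2(\Gamma_1+\Gamma_2)$ with $\Gamma_0\ge0$. Here $\Gamma_1$ is the law of $(x+X_{\ell+1},\eta_{\ell+1})$ under $H\,\mathbb P_\mu$, and $\Gamma_2$ is its primed analogue. The contribution of $\Gamma_1+\Gamma_2$ to $\psi_{s_1+n}(\eta)$ is $e^{\mathrm itw\cdot x}a+e^{\mathrm itw\cdot x'}a'$, where
$$
a=\mathbb E_\mu\big[He^{\mathrm itw\cdot X_{\ell+1+n}}\big],\qquad|a-a'|\le C\ell^{-\beta}.
$$
Its modulus is at most $\varrho(|a|+|a'|)+|a-a'|$, where $\varrho=|\cos(tw\cdot(z-z')/2)|$. By the Markov property,
$$
|\psi_{s_1+n}(\eta)|\le\int|\psi_n|\,d\big(\Gamma_0+\varrho c_2(\Gamma_1+\Gamma_2)\big)+C\ell^{-\beta}.
$$
The measure on the right has mass at most $1-ct^2$.

Now put $s=\ell+s_1$, and let the chain run for $\ell$ steps first. Use the last bound when $\eta_\ell\in\mathcal B(\theta_0,L)$, and $|\psi_{s_1+n}|\le P^{s_1}|\psi_n|$ otherwise. Since $|\psi_n|\le b+(|\psi_n|-b)_+$, estimate (4.6) gives
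$$
|\psi_{s+n}(\eta)|\le(1-ct^2)b+P^s(|\psi_n|-b)_+(\eta)+C\ell^{-\beta}
$$
for all $b\in[0,1]$ and all $\eta$ with $[\eta]_{3/5}\le\ell^\beta$. The remaining $\eta$ have $\pi$-measure at most $C\ell^{-\beta}$. Hence
$$
J_m=\int\big(|\psi_{ms}|-(1-ct^2)^m\big)_+\,d\pi
$$
satisfies $J_0=0$ and $J_{m+1}\le J_m+C\ell^{-\beta}$.

Take $m=\lfloor\ell^{\beta/2}\rfloor$ and $t=\ell^{-\beta/8}$. Then $\mathbb E_\pi e^{\mathrm itw\cdot Z_{ms}}\to0$ as $\ell\to\infty$. But (5.2) gives $t\sigma_{ms}\to0$, so the same quantity tends to $1$. This contradiction completes the proof. ∎

### 5.3 Proof of Theorem 3.5: Two walkers in one environment

Suppose that Assumption 2 holds. Theorem 3.4 shows that $\Sigma$ is positive definite.

For $\ell$ a power of two, define
$$
\mathsf m_\ell(\eta)=\mathbb E_\eta Z_\ell,\qquad\Delta_i=Z_{(i+1)\ell}-Z_{i\ell}-\mathsf m_\ell(\eta_{i\ell}),\qquad M_k=\sum_{i<\lfloor k/\ell\rfloor}\Delta_i .
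$$
The $\Delta_i$ are martingale differences. By Lemma 5.2,
$$
|\Delta_i|\le C\ell,\qquad\big|\mathbb E[\Delta_i\Delta_i^\top|\mathcal F_{i\ell}]-\ell\Sigma\big|\le CW(\eta_{i\ell})^C\ell^{1-c}.\tag{5.4}
$$
We also have
$$
\Big\|\max_{k\le n}|Z_k-M_k|\Big\|_{L^2(\mathbb P_\eta)}\le CW(\eta)^C\sqrt n\,\ell^{-c}+C\ell.\tag{5.5}
$$
To see this, put $A^\ell_j=\sum_{i<j}\mathsf m_\ell(\eta_{i\ell})$ and $\rho_\ell=\|\max_{j\ell\le n}|A^\ell_j|\|_2$. Since $\mathsf m_{2\ell}=\mathsf m_\ell+P^\ell\mathsf m_\ell$, the process $A^\ell_{2j}-A^{2\ell}_j$ is a martingale. Apply Doob's inequality to it, and bound the largest single summand by the root of the sum of squares. This gives $\rho_\ell\le\rho_{2\ell}+CW(\eta)^C\sqrt n\,\ell^{-c}$. As $\rho_\ell=0$ for $\ell>n$, (5.5) follows.

Let $X,X'$ be two walkers that are independent given $\omega$. Enlarge $\mathcal F_n$ to include both, and use primes for the second. Each walker keeps its Markov property in this filtration. During $\ell$ steps, a walker can only meet particles that start within distance $2R\ell$ of it. Consequently,
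$$
\Delta_i\text{ and }\Delta_i'\text{ are independent given }\mathcal F_{i\ell}\text{ on }\{|X_{i\ell}-X'_{i\ell}|>4R\ell\}.\tag{5.6}
$$
Fix $\gamma>0$ with $C\gamma<c/2$, where $C,c$ are the exponents in (5.4) and (5.5). Call the pair *$r$-separated* at time $k$ if $|X_k-X'_k|\ge r$ and $W(\eta_k)\vee W(\eta'_k)\le r^\gamma$.

**Lemma 5.3.** *For every sufficiently large integer $A$ there is $r_0$ with the following property. Suppose that the pair starts $r$-separated, for an integer $r\ge r_0$. Then, with probability at least $\frac12$, its distance stays at least $\sqrt r$ up to time $A^4r^2$, and it is $Ar$-separated at that time.*

*Proof.* Consider any sequence of $r$-separated initial states with $r\to\infty$. Let $\ell$ be the largest power of two with $4R\ell<\sqrt r$, and let $\tau$ be the first time the distance is below $\sqrt r$. Define $\widetilde M'$ from $M'$ by multiplying each $\Delta'_i$ with $i\ell\ge\tau$ by an independent uniform sign. By (5.6), $M$ and $\widetilde M'$ have zero predictable covariation.

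Rescale time by $r^2$ and space by $r$. By (5.4) and the choice of $\gamma$, the jumps tend to zero uniformly, and each predictable quadratic variation tends to $t\Sigma$ in probability. By the martingale central limit theorem [10, Theorem 7.1.4], $M-\widetilde M'$ converges to a Brownian motion $B$ with covariance $2\Sigma$. By (5.5), up to time $\tau\wedge A^4r^2$, the process $X-X'$ differs from $X_0-X_0'+M-\widetilde M'$ by $o(r)$ in probability.

Since $d\ge3$, we can choose $\varepsilon>0$ and $A$ so that each of the events
$$
\inf_t|y+B_t|>\varepsilon,\qquad|y+B_{A^4}|>2A
$$
has probability at least $0.9$, uniformly in $|y|\ge1$. By Theorem 3.2, each final value of $W$ exceeds $(Ar)^\gamma$ with probability at most $CA^{-\gamma}$, which is at most $0.1$ for large $A$. The required probability thus has lower limit at least $0.6$. ∎

From now on the initial law is $\nu_\lambda$ and $X_0=X'_0=0$.

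**Lemma 5.4.** *For $1\le\ell\le n$, we have $\mathbb E\,\#\{k\le n:|X_k-X'_k|\le4R\ell\}\le Cn^{1/2}\ell^4$.*

*Proof.* By Theorem 3.2, outside an event of probability $C/n$,
$$
[\eta_k]_{7/10}\vee[\eta_k']_{7/10}\le n^{1/100}\tag{5.7}
$$
holds for all $k\le n$. Fix $A\ge2^{100}$ and a large integer $r_0$ as in Lemma 5.3.

From any state satisfying (5.7), the pair is $r_0$-separated after $\lceil n^{1/10}\rceil+r_0$ steps with probability at least $c$. Indeed, after the first $\lceil n^{1/10}\rceil$ steps, Theorem 3.2 shows that both values of $W$ are at most a constant with probability at least $\frac12$. Take distinct $z,z'\in\mathcal U$, and order them so that $r_0$ jumps $z$ of $X$ and $r_0$ jumps $z'$ of $X'$ lead to distance at least $r_0$. By Assumption 2, these jumps can be forced by coins independent of the environment, with probability $\kappa^{2r_0}$. Given this outcome, Theorem 3.2 for a constant jump rule bounds the mean of $W$ uniformly in $r_0$. This proves the assertion for large $r_0$.

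An *attempt* consists of this initial phase, followed by the stages of Lemma 5.3 with $r=r_0A^j$ for $0\le j\le\lceil\log_An\rceil$. It ends as soon as a requirement fails, and the next attempt then begins. We stop after a success, or when a starting time exceeds $n$ or violates (5.7).

Each attempt succeeds with conditional probability at least $c2^{-\log_An}\ge cn^{-1/100}$, and a successful one lasts beyond time $n$. The mean number of attempts is therefore at most $Cn^{1/100}$. An attempt spends at most $C(n^{1/10}+\ell^4)$ steps within distance $4R\ell$, because the stages with $\sqrt r\le4R\ell$ have total length at most $C\ell^4$. Multiplying the two bounds proves the lemma. ∎

*Proof of Theorem 3.5.* Write $\mathbb P^\omega,\mathbb E^\omega$ for conditioning on $\omega$, and let $B$ now be a Brownian motion with covariance $\Sigma$.

*Step 1: characteristic functions.* For a finite sum $\mathcal L(f)=\sum_ja_j\cdot f(t_j)$, put $|\mathcal L|=\sum_j|a_j|$. We claim that, for some $c_3>0$,
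$$
\mathbb E\big|\mathbb E^\omega e^{\mathrm i\mathcal L(B^n)}-\mathbb Ee^{\mathrm i\mathcal L(B)}\big|^2\le C(1+|\mathcal L|)^4n^{-c_3}.\tag{5.8}
$$
Take a power of two $\ell\asymp n^{1/20}$. By (5.5), at a cost of $C|\mathcal L|n^{-c}$ in $L^2$, we may replace $\mathcal L(B^n)$ by
$$
Y=n^{-1/2}\sum_i\bar a_i\cdot\Delta_i,\qquad\bar a_i=\sum_{j:\,nt_j\ge(i+1)\ell}a_j .
$$
Let $\phi_i=\exp(-\ell\,\bar a_i^\top\Sigma\bar a_i/2n)$. By Taylor's formula, (5.4) and (5.6), the conditional expectation of $\exp(\mathrm i\,\bar a_i\cdot(\Delta_i-\Delta_i')/\sqrt n)$ given $\mathcal F_{i\ell}$ differs from $\phi_i^2$ by at most
$$
C(1+|\mathcal L|)^4\Big(\big(W(\eta_{i\ell})+W(\eta'_{i\ell})\big)^C\frac{\ell^{1-c}}n+\frac{\ell^3}{n^{3/2}}+\frac{\ell^2}n\mathbf 1_{\{|X_{i\ell}-X'_{i\ell}|\le4R\ell\}}\Big).
$$
Condition successively on the blocks and use Lemma 5.4. This gives
$$
\Big|\mathbb Ee^{\mathrm i(Y-Y')}-\prod_i\phi_i^2\Big|\le C(1+|\mathcal L|)^4\big(\ell^{-c}+\ell^6n^{-1/2}\big).
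$$
The same bound holds for $|\mathbb Ee^{\mathrm iY}-\prod_i\phi_i|$. Moreover, $\prod_i\phi_i$ is within $C|\mathcal L|^2\ell/n$ of $\mathbb Ee^{\mathrm i\mathcal L(B)}$. Since $\mathbb E|\mathbb E^\omega e^{\mathrm iY}|^2=\mathbb Ee^{\mathrm i(Y-Y')}$, expanding the square proves (5.8).

*Step 2: a quenched modulus of continuity.* The function $\Psi(y)=\int_0^1(1-\cos sy)^2\,ds$ satisfies $c\mathbf 1_{\{|y|\ge1\}}\le\Psi(y)\le y^4$. It is an average of trigonometric polynomials with frequencies at most $2$.

Let $U$ be a coordinate of the increment of $B^n$ over a dyadic interval of length $2^{-j}$. Applying (5.8) to $\Psi(2^{j/8}U)$ gives
$$
\mathbb P^\omega(|U|>2^{-j/8})\le C2^{-3j/2}+\varepsilon_U(\omega),\qquad\varepsilon_U\ge0,\quad\mathbb E\varepsilon_U\le C2^{j/4}n^{-c_3/2}.
$$
Use this when $2^j\le n^{c_3/8}$. For larger $j$, use $\mathbb P(|U|>2^{-j/8})\le C2^{-3j/2}$, which follows from Lemma 5.2 and Theorem 3.2. Summing over the intervals, we obtain $\varepsilon_n(\omega)\ge0$ with $\mathbb E\varepsilon_n\le Cn^{-c}$ such that, for every $j_0$,
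$$
\mathbb P^\omega\big(\text{for some $j\ge j_0$, a dyadic increment of $B^n$ of level $j$ exceeds }2^{-j/8}\big)\le C2^{-j_0/2}+\varepsilon_n(\omega).\tag{5.9}
$$

*Step 3: conclusion.* Let $n_k=k^N$ with $N$ large. By the Borel–Cantelli lemma, almost surely $\varepsilon_{n_k}\to0$, and the characteristic functions in (5.8) converge along $(n_k)$ for every $\mathcal L$ with rational data. By (5.9) and dyadic chaining, the quenched laws of $B^{n_k}$ are tight. They therefore converge to the law of $B$.

For $n_k\le n\le n_{k+1}$ we have $B^n(t)=\sqrt{n_{k+1}/n}\,B^{n_{k+1}}(tn/n_{k+1})$. Since $n_{k+1}/n_k\to1$, the whole sequence converges. ∎

## Appendix

*Proof of Lemma 2.1.* The differences of points of $\operatorname{supp}p$ generate a lattice of rank $d$. Hence $|\hat p|=1$ at only finitely many points of the torus, and $1-|\hat p|$ grows quadratically near each of them. Fourier inversion gives $\max_xp_j(x)\le C(1+j)^{-d/2}\le K_j$.

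For the second assertion it suffices to treat $p$, since the same argument applies to $p(-\,\cdot)$. Let $A_0$ consist of the starting point, and set $A_j=(A_{j-1}+\operatorname{supp}p)\setminus\{x_j\}$. These are the points reachable at time $j$ while avoiding the sequence. Finite nonempty subsets of $\mathbb Z^d$ satisfy $\#(A+B)\ge\#A+\#B-1$, and $\#\operatorname{supp}p\ge3$. Thus $\#A_m\ge m$, and
$$
\frac1{\#A_m}\sum_{y\in A_m}\sum_{j\ge1}p_j(x_{m+j}-y)\le\sum_{j\ge1}\Big(\frac1m\wedge K_j\Big).
$$
Fix $m$, depending only on $p$, for which the right side is at most $\frac12$. Then some $y\in A_m$ has the property that a walk at $y$ at time $m$ avoids the rest of the sequence with probability at least $\frac12$. The walk reaches this $y$, avoiding the sequence on the way, with probability at least $p_{\min}^m$, where $p_{\min}$ is the smallest positive value of $p$. We may take $e_*=p_{\min}^m/2$. ∎
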